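\documentclass[leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\title{The optimal systolic inequality in genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Riemannian metric on the closed orientable surface of genus two satisfies $\Area\geq \frac{12}{\pi+4\sqrt3}\sys^2$, and that the constant is optimal. The same holds for the homological systole. The extremal metric is unique up to scaling and isometry. It lies in the conformal class of the Bolza surface and is flat outside six rotationally symmetric disks.

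The proof assigns a conformal structure of small extremal length to each member of a six-dimensional family of weighted curve systems. The family is built from the Siegel space of degree two, and a degree argument shows that it reaches every conformal class.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
For a closed Riemannian surface $(M,g)$ other than the sphere, let $\sys(M,g)$ be the least length of a non-contractible loop. The basic problem of systolic geometry is to determine
$$\sigma(M)=\inf_g \frac{\Area(M,g)}{\sys(M,g)^2}$$
and to find the metrics that realize it. So far this has been done for three surfaces.

\medskip
\textbf{The inequalities of Loewner, Pu and Bavard} \cite{Pu,Bavard}. The value of $\sigma$ is $\sqrt3/2$ for the torus, $2/\pi$ for the projective plane, and $2\sqrt2/\pi$ for the Klein bottle.
\medskip

The first two results have sharp Finsler analogues, which Ikonen, Marti and Vikman \cite{IMV} recently extended to length spaces. The list of surfaces, however, has not grown since 1986; see the introductions of \cite{IMV,KS26}. In particular, it contains no surface of negative Euler characteristic.

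The first orientable case left open is the surface $\Sigma$ of genus two. Gromov \cite{Gromov} proved $\sigma(\Sigma)\geq 3/4$, and Katz and Sabourau \cite{KSLoewner} proved $\sigma(\Sigma)\ge\sqrt3/2$. The ball comparison theorem of Chodosh and Vikman \cite{CV} gives $\sigma(\Sigma)\geq\pi/\operatorname{arcosh}^2 3\approx1.011$, as observed in \cite{Li}. An upper bound comes from the following result.

\medskip
\textbf{The nonpositively curved case} \cite{KSCAT}. Every nonpositively curved metric on $\Sigma$ satisfies $\Area\geq3(\sqrt2-1)\sys^2$, where $3(\sqrt2-1)\approx1.243$. Equality holds for a piecewise flat metric on the Bolza surface $y^2=x^5-x$.
\medskip

Katz and Sabourau suggested in \cite{KSCAT} that the unrestricted extremal metric might also be conformal to the Bolza surface. By a theorem of Sabourau \cite{Sabourau}, it cannot be flat with conical singularities. The local structure of extremal metrics was studied by Calabi \cite{Calabi} and Bryant \cite{Bryant}, and numerically by Naseer and Zwiebach \cite{NZ}.

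\subsection{Main results}
We first describe a metric. Take the boundary of a regular octahedron with edge length $\sqrt3$, and identify $\Sigma$ with its double cover branched at the six vertices. This gives a flat metric $g_0$ with six cone points of angle $8\pi/3$. On the disk of radius $3/4$ about each cone point, write
$$g_0=\tfrac9{16}\,dR^2+R^2d\varphi^2,\qquad 0\le R<1,\quad \varphi\in\R/2\pi\Z.$$
Let $g_*$ be equal to $g_0$ outside these disks, and put
\begin{equation}\label{eq:lens}
g_*=\Big(\frac34+\frac1{4\sqrt{1-R^2}}\Big)^2dR^2+R^2d\varphi^2
\end{equation}
inside them. We call the six disks \emph{lenses}. With radial arclength as a coordinate, $g_*$ is a continuous Riemannian metric, smooth away from the boundaries of the lenses. By its symmetry, it is conformal to the Bolza surface.

Let $\sys_H\geq\sys$ denote the least length of a homologically nontrivial loop.

\begin{theorem}\label{thm:main}
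Every continuous Riemannian metric $g$ on the closed orientable surface $\Sigma$ of genus two satisfies
$$\Area(\Sigma,g)\ \geq\ \frac{12}{\pi+4\sqrt3}\,\sys_H(\Sigma,g)^2.$$
Equality holds if and only if $g$ is isometric to a multiple of $g_*$. The same statements hold with $\sys$ in place of $\sys_H$. In particular,
$$\sigma(\Sigma)=\frac{12}{\pi+4\sqrt3}=1.19168\ldots$$
\end{theorem}

Throughout the paper we write
$$L=2\sqrt3+\frac\pi2,\qquad \Lambda=\frac L6=\frac{\pi+4\sqrt3}{12}=0.839149\ldots$$
The theorem follows from two propositions. The first one gives sharpness.

\begin{proposition}\label{prop:metric}
The metric $g_*$ has $\sys=\sys_H=L$ and $\Area=6L$.
\end{proposition}

A \emph{band system} on a Riemann surface $X$ is a finite family of continuous, homotopically nontrivial $W^{1,2}$ maps $\psi_e\colon X\to\R/\Z$, together with weights $\nu_e\geq0$ of sum one. Its \emph{energy} is the conformal invariant
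$$\cE=\int_X\Big(\sum_e\nu_e|d\psi_e|\Big)^2dA .$$

\begin{proposition}\label{prop:bands}
Every Riemann surface of genus two other than the Bolza surface carries a band system with $\cE<\Lambda$.
\end{proposition}

We do not construct this system from the given Riemann surface. We start instead with weighted bands on a topological surface, and choose the conformal structure point by point so as to minimize their energy. The energy can then be bounded by quadratic forms in the weights. The resulting Riemann surface is not explicit, but a degree argument shows that every Riemann surface arises in this way.

Several ingredients have predecessors. The energy above appears in the dual program of Headrick and Zwiebach \cite{HZ}. A curved disk surrounded by flat pieces occurs in Calabi's ``fried egg'' metric on the hexagon \cite{Calabi}, and in the numerical solutions of \cite{NZ}. Metrics of the form \eqref{eq:lens} are relatives of Tannery's surfaces \cite[Chapter 4]{Besse} and of the Eaton lens in optics. Our parameter space consists of intersections of Voronoi cones with the Siegel space, a construction used by MacPherson and McConnell \cite{MM}. We prove the properties of these cells that we need.

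\subsection{Structure of the paper}
Section \ref{sec:pre} contains the pointwise minimization and the notation for curve systems. Proposition \ref{prop:metric} is proved in Section \ref{sec:metric}. In Section \ref{sec:energy} we bound energies by quadratic forms in the weights. In Section \ref{sec:weights} we select the weights and estimate these forms. Section \ref{sec:proof} contains the degree argument and the proofs of Proposition \ref{prop:bands} and Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:pre}

\subsection{Energy}
A continuous Riemannian metric determines a Riemann surface by the measurable Riemann mapping theorem.

\begin{lemma}\label{lem:coarea}
If the Riemann surface of $g$ carries a band system of energy $\cE$, then $\sys_H(g)^2\leq\cE\cdot\Area(g)$. Equality forces $\sum\nu_e|d\psi_e|_g$ to be constant almost everywhere.
\end{lemma}

\begin{proof}
If $\psi_e$ is smooth, each regular level set has a homologically nontrivial component. Hence $\int|d\psi_e|\,dA\geq\sys_H$ by the coarea formula. The general case follows by smooth approximation. Now sum over $e$ and apply the Cauchy--Schwarz inequality.
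\end{proof}

Let $\xi=(\xi_j)$ be a finite family of covectors on a plane with inner product $h$. The inner products $c$ with the same area form as $h$ form a hyperbolic plane. Put
$$\cD(\xi)=\inf_c\Big(\sum_j|\xi_j|_c\Big)^2.$$
On a surface, the measure $\cD(\xi)\,dA_h$ does not depend on $h$. If $\alpha_j$ is the argument of $\xi_j$, we write $M_0=\sum|\xi_j|$ and $M_2=\sum|\xi_j|e^{2i\alpha_j}$. The infimum is attained at $c=h$ exactly when $M_2=0$, since the function being minimized is convex in $c$.

\begin{lemma}\label{lem:D}
The function $\cD$ is continuous, and
\begin{align}
\cD(\xi)&\leq4\sum_{i<j}|\xi_i\wedge\xi_j|,\label{eq:D1}\\
\cD(\xi)&\leq M_0^2-\tfrac12|M_2|^2=\sum_{i,j}|\xi_i||\xi_j|\big(\tfrac12+\sin^2(\alpha_i-\alpha_j)\big).\label{eq:D2}
\end{align}
For small $|M_2|/M_0$, the bound \eqref{eq:D2} holds for an inner product $c$ at distance $O(|M_2|/M_0)$ from $h$.
\end{lemma}

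\begin{proof}
If all $\xi_j$ are parallel, then $\cD=0$. Otherwise the function being minimized is proper, locally uniformly in $\xi$. At its minimum $M_2=0$, so
$$\tfrac12M_0^2=\sum_{i,j}|\xi_i||\xi_j|\sin^2(\alpha_i-\alpha_j)\leq2\sum_{i<j}|\xi_i\wedge\xi_j|.$$
This proves \eqref{eq:D1} and continuity. Next, $(\sum|\xi_j|_c)^2\leq M_0\sum|\xi_j|_c^2/|\xi_j|$. The tensor $\sum\xi_j\otimes\xi_j/|\xi_j|$ has eigenvalues $(M_0\pm|M_2|)/2$. The infimum of the right side over $c$ is therefore $M_0(M_0^2-|M_2|^2)^{1/2}$, and the minimizing $c$ is the one that makes this tensor scalar. The remaining claims follow.
\end{proof}

The integral over a set of the nonnegative function $4\sum_{i<j}|\xi_i\wedge\xi_j|-\cD(\xi)$ will be called the \emph{saving} on that set.

For $\varepsilon>0$, let $c^\varepsilon(h,\xi)$ be the minimizer of the strictly convex proper function
\begin{equation}\label{eq:reg}
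c\mapsto\Big(\sum_j|\xi_j|_c\Big)^2+\varepsilon\big(\cosh\operatorname{dist}(c,h)-1\big).
\end{equation}
It equals $h$ when $M_2=0$, and in particular when $\xi=0$. Let $\cT$ be the Teichm\"uller space of $\Sigma$.

\begin{lemma}\label{lem:select}
Let $h_t$ be measurable metrics and $\xi_t$ finite families of $1$-forms on $\Sigma$, both continuous in measure in a parameter $t$ from a compact metric space. Suppose that $h_t$, $h_t^{-1}$ and $\xi_t$ are uniformly bounded. Then $c_t=c^\varepsilon(h_t,\xi_t)$ defines a continuous map to $\cT$, and
$$\int\Big(\sum_j|\xi_{j,t}|_{c_t}\Big)^2dA_{h_t}\leq\int\cD(\xi_t)\,dA_{h_t}+o(1)$$
as $\varepsilon\to0$, uniformly in $t$.
\end{lemma}

\begin{proof}
The minimizer depends continuously on the data. For fixed $\varepsilon$, comparison with $c=h$ bounds its distance from $h$. The Beltrami coefficients are thus continuous in measure and bounded away from modulus one, so the map to $\cT$ is continuous by \cite{AB}. The minimum of \eqref{eq:reg} decreases to $\cD$ as $\varepsilon\to0$. By Dini's theorem, the convergence is uniform on bounded sets.
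\end{proof}

\subsection{Graphs}
We regard $\Sigma$ as the double cover of a sphere with six labelled points. Then $\cT$ is also the Teichm\"uller space of this marked sphere. Its pure mapping class group $\Gamma$ acts freely on $\cT$, and $\cM=\cT/\Gamma$ is a connected $6$-manifold. Every Riemann surface of genus two is represented in $\cM$. All metrics constructed below are invariant under the covering involution.

A \emph{graph} is an isotopy class of embedded graphs in the sphere, without loops or multiple edges, whose vertices are the marked points. An edge $e$ lifts to a nonseparating simple closed curve $\gamma_e\subset\Sigma$. Its class $v_e\in H=H_1(\Sigma;\R)$ is defined up to sign. Let $\omega$ be the intersection form. Then $\omega(v_e,v_f)=\pm1$ if $e$ and $f$ are adjacent, and $\omega(v_e,v_f)=0$ otherwise.

For weights $\nu_e\geq0$ of sum one, let $w_x$ be the total weight at the vertex $x$, and put
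$$S=\sum_e\nu_e^2,\qquad P=\sum_{e,f}\nu_e\nu_f\,\omega(v_e,v_f)^2=\sum_xw_x^2-2S.$$

Four kinds of graphs will occur: the \emph{octahedron}, the triangular \emph{prism}, the \emph{wheel} with five spokes, and the \emph{broken wheel}, which is a wheel with one spoke removed.

\section{The extremal metric}\label{sec:metric}

In this section, $e$ ranges over the twelve edges of the octahedron defining $g_0$. Each $\gamma_e$ is a closed $g_0$-geodesic. Let $B_e$ be its closed $g_0$-neighbourhood of radius $3/4$, which is half the height of a face. This annulus consists of two rectangles and four circular sectors of angle $\pi/3$, and it contains two lenses.

We define $p_e\colon B_e\to[-1,1]$ as follows. Outside the lenses, $p_e$ is $4/3$ times the signed $g_0$-distance to $\gamma_e$. In a lens, put
$$z=\sqrt{1-R^2},\qquad\varrho=\frac{1-z}{1+z},\qquad\Theta(\alpha)=\tfrac34\alpha+\tfrac14\beta,$$
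where $\tan\beta=z\tan\alpha$, and $\beta$ is the continuous branch that equals $\alpha$ on $\frac\pi2\Z$. If $\gamma_e$ leaves the centre along the ray $\varphi=\theta$, define $\alpha=\alpha_e$ and $p_e$ by
\begin{equation}\label{eq:p}
\varphi+\Theta(\alpha)=\theta,\qquad p_e=R\sin\alpha.
\end{equation}
Replacing $\theta$ by $\theta+\pi$ changes the sign of $p_e$, so the signs can be matched with the signed distance. Note that
$$\Theta'(\alpha)=\frac34+\frac{z}{4(1-p_e^2)}.$$

\begin{lemma}\label{lem:lens}
With respect to $g_*$, the following hold.
\begin{enumerate}
\item The function $p_e$ is Lipschitz, and equals $1$ and $-1$ on the two components of $\partial B_e$.
\item Almost everywhere, the family $(dp_e)$ has $M_0=4$ and $M_2=0$. In a lens, $\frac14\sum_e|dp_e|e^{2in\alpha_e}$ vanishes for $n=1,2$ and has modulus $\varrho$ for $n=3$.
\item If $e$ and $f$ are disjoint, then so are the interiors of $B_e$ and $B_f$. If they are adjacent, then $dp_e\wedge dp_f$ does not change sign.
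\item The $1$-form dual to the unit tangent field of the level curves of $p_e$ is closed on the interior of $B_e$, and has period $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along a level curve of $p_e$ in a lens, $d\alpha/dR=-\tan\alpha/R$ and $d\beta/dR=-\tan\alpha/(Rz)$. By \eqref{eq:p}, this gives $R\,d\varphi/dR=(\frac34+\frac1{4z})\tan\alpha$. Thus the level curve makes the angle $\alpha$ with the radial direction. Since $\partial_\varphi p_e=-R\cos\alpha/\Theta'$, we obtain
$$|dp_e|=1/\Theta'(\alpha)\leq4/3.$$
As $R\to1$, the angle $\alpha$ tends to $\frac43(\theta-\varphi)$ if $|\theta-\varphi|\leq\frac{3\pi}8$, and to $\frac\pi2$ if $\frac{3\pi}8\le\theta-\varphi\le\frac{5\pi}8$. The other half of the circle is symmetric. The flat polar angle is $4\varphi/3$, so $p_e$ and the direction of its level curves match those in the rectangles. This proves (1).

The midlines cut each face into a central triangle and three corner triangles, and each lens is tangent to the midlines around it. A central triangle lies in the bands of the three sides of its face. Outside the lens, a corner triangle has two components. Each of them lies in the bands of three consecutive edges at the corner. So almost every flat point lies in exactly three bands, at mutual angles $\pi/3$. This gives (2) outside the lenses.

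In a lens, put $\mu=e^{2i\alpha}$. Then $e^{2i\beta}=(\mu+\varrho)/(1+\varrho\mu)$, so
$$e^{8i\Theta}=b(\mu):=\mu^3\,\frac{\mu+\varrho}{1+\varrho\mu}$$
is a Blaschke product. The four bands have $\theta=j\pi/4$, so their directions $\mu_j$ are the solutions of $b(\mu)=\zeta:=e^{-8i\varphi}$. Moreover, $|b'(\mu_j)|=4\Theta'(\alpha_j)$. Partial fractions give Clark's formula \cite{Clark}
$$\frac{\zeta+b(\mu)}{\zeta-b(\mu)}=\sum_j\frac1{4\Theta'(\alpha_j)}\,\frac{\mu_j+\mu}{\mu_j-\mu}.$$
The left side is $1+2\varrho\bar\zeta\mu^3+O(\mu^4)$. Comparing coefficients proves (2).

The description of the flat part also shows that two bands overlap only if their edges share a vertex. In the lens at that vertex, the angle from one band to the other stays in an interval $(k\pi,(k+1)\pi)$, because $\Theta$ is increasing and commutes with translation by $\pi$. On the flat part of the intersection of two rectangles, the angle is constant and agrees with its limit from the lens along an arc. This proves (3).

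For (4), put $y=R\cos\alpha$ and $F=\frac34y+\frac14\arctan(y/z)$ in a lens. Since $y^2+z^2=1-p_e^2$, along a level curve $dF=(\frac34+\frac1{4z})\,dy$, which is arclength. Also $\partial_\alpha F=-p_e\Theta'$, so $\partial_\varphi F=R\sin\alpha$. Hence $dF$ is the form in question. Where the level curves leave the lens, $|F|$ equals the flat coordinate along the edge plus $\pi/8$. The form is therefore closed, and its period is $2(\sqrt3+\pi/4)=L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:metric}]
By (1) and (4), $\int_{B_e}|dp_e|\,dA=2L$. Summing over $e$ and using (2) gives $\Area(g_*)=6L$. The curves $\gamma_e$ have length $L$, so it remains to show that no non-contractible loop is shorter.

We have $g_*\geq g_0$ and $L<3\sqrt3$. The metric $g_0$ is locally CAT(0), and every free homotopy class has a shortest representative that is a closed chain of saddle connections. Measured in units of the edge length, the saddle connections shorter than $3$ have length $1$, $\sqrt3$ or $\sqrt7$. Those of length $\sqrt3$ join opposite vertices of the octahedron. Those of length $1$ or $\sqrt7$ join adjacent vertices, because the colouring of the vertices by opposite pairs develops to the $3$-colouring of the triangular lattice. So a closed chain shorter than three units consists of two edges, and it is one of the $\gamma_e$.

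Now lift a loop homotopic to $\gamma_e$ to the annular cover, and apply the $g_0$-nearest point projection onto the convex set $B_e$. This does not increase $g_0$-length. It sends the exterior of $B_e$ to $\partial B_e$, along which $g_*$-length and $g_0$-length agree. Hence it does not increase $g_*$-length. By (4), the projected loop has length at least $L$.
\end{proof}

\section{Energy estimates}\label{sec:energy}

Let $f_e$ be a Lipschitz function near $\gamma_e$ that vanishes exactly on $\gamma_e$ and changes sign there. For small $\delta$, it defines a homotopically nontrivial map $\psi_e\colon\Sigma\to\R/\Z$ by
\begin{equation}\label{eq:psi}
\psi_e=\frac{f_e}{2\delta}\ \text{ on }\{|f_e|\leq\delta\},\qquad\psi_e=\frac12\ \text{ elsewhere}.
\end{equation}
We estimate $I=\int\cD\big((\nu_e\,d\psi_e)_e\big)\,dA$. By Lemma \ref{lem:select}, this is the energy for a suitable conformal structure, up to an arbitrarily small error.

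\subsection{Bands of the extremal metric}
Here we take $f_e=p_e$ and $0<\delta\leq1$. By Lemma \ref{lem:lens}(3), we have $\int|d\psi_e\wedge d\psi_f|=\omega(v_e,v_f)^2$. Hence
\begin{equation}\label{eq:2P}
I=2P-(\text{total saving})\leq2P.
\end{equation}

\begin{lemma}\label{lem:Q}
For $\delta=1$, we have $I\leq Q:=\sqrt2\,P+(12\Lambda-6\sqrt2)\,S$.
\end{lemma}

\begin{proof}
Integrating \eqref{eq:D2} gives $I\leq\sum q_{ef}\nu_e\nu_f$. Since $\frac12+s^2\geq\sqrt2\,|s|$, we have $q_{ef}\geq\sqrt2$ for adjacent edges. By Lemma \ref{lem:lens}(2), every row sum of $(q_{ef})$ equals $2\int|d\psi_e|\,dA=12\Lambda$. Each edge has six neighbours, so
$$\sum q_{ef}\nu_e\nu_f=12\Lambda S-\sum_{e<f}q_{ef}(\nu_e-\nu_f)^2\leq12\Lambda S-\sqrt2\,(6S-P).\qedhere$$
\end{proof}

Next we bound the saving at a vertex that carries three weights $t_1,t_2,t_3$. Write
$$(t_1,t_2,t_3)=(m+a+b,\ m-2a,\ m+a-b),$$
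and define the symmetric quadratic forms
\begin{align*}
G(t)&=0.7\,m^2-1.25\sum(t_i-m)^2=0.7\,m^2-7.5\,a^2-2.5\,b^2,\\
G'(t)&=0.417\sum_{i\neq j}t_it_j-0.434\sum t_i^2.
\end{align*}
Both are nonpositive if some $t_i$ vanishes.

\begin{lemma}\label{lem:shrink}
Let $0<\delta\leq1$. If the weights at a vertex are $t_1,t_2,t_3,0$ in cyclic order, then the saving on the disk $D=\{R<\delta\}$ is at least $G(t)$.
\end{lemma}

\begin{proof}
Let $x_1$ be the value of $\int_D|d\psi_i\wedge d\psi_j|$ for cyclically consecutive bands, and $x_2$ its value for the other pairs. Put $Y=2x_1+x_2$. Let $z_0$ and $\varrho_0\in[0,1]$ be the values of $z$ and $\varrho$ at $R=\delta$. Since $dA=\frac14(3z+1)\,|dz\,d\varphi|$, we have
$$E:=\delta^{-2}\Area(D)=\pi(1+\varrho_0/4).$$
Apply the proof of Lemma \ref{lem:Q} on $D$, where the row sums equal $E$. It shows that the saving is at least
\begin{equation}\label{eq:saving}
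\tfrac12(Y-x_2)\,U+x_2V-E\sum t_i^2,
\end{equation}
where
$$U=(4-2\sqrt2)\,t_2(t_1+t_3)+2\sqrt2\sum t_i^2,\qquad V=(4-2\sqrt2)\,t_1t_3+\sqrt2\sum t_i^2.$$

We claim that $\pi/4\leq x_2\leq1$. The upper bound is clear. On $[0,\pi/2]$ we have $\Theta(\alpha)\leq\alpha$. So on $\partial D$, the function $p_e/\delta$ has the sign of $\sin(\theta-\varphi)$ and at least its modulus. Therefore $(p_1,p_3)/\delta$ maps $\partial D$ to a curve that winds once around the open unit disk, and the claim follows.

To bound $Y$, let $q$ be the cubic polynomial that agrees with $\sqrt u$ at $0$ and $1$, and to first order at $\frac12$. The fourth derivative of $\sqrt u$ is negative, so $\sqrt u\geq q(u)$ on $[0,1]$. The leading coefficient of $q$ is $4-2\sqrt2$. Substituting $u=\sin^2\tau$ gives
$$|\sin\tau|\geq\frac{1+\sqrt2}4+k_1\cos2\tau+k_2\cos4\tau-\frac{2-\sqrt2}{16}\cos6\tau$$
for some constants $k_1,k_2$. By Lemma \ref{lem:lens}(2),
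$$Y\geq\frac{1+\sqrt2}4\,E-\frac{2-\sqrt2}{16}\,\delta^{-2}\int_D\varrho^2\,dA.$$
Since $3z+1\leq\frac98(1+z)^2$, the last integral is at most $\frac{3\pi}{16}(1-z_0)^3\leq\frac{3\pi}{16}\delta^2\varrho_0$. Hence $Y\geq1.896+0.452\,\varrho_0$.

As $U\geq0$, we may substitute this bound in \eqref{eq:saving}. After subtracting $G$, we obtain a quadratic form in $(m,a,b)$ that is affine in $(\varrho_0,x_2)\in[0,1]\times[\pi/4,1]$. Its nonzero coefficients at the four corners are as follows, rounded to three decimals.
$$\begin{array}{c|cccc}
(\varrho_0,x_2)&m^2&ma&a^2&b^2\\\hline
(0,\pi/4)&0.141&0.539&3.056&0.659\\
(0,1)&0.141&1.293&3.811&0.408\\
(1,\pi/4)&0.232&0.010&1.120&0.367\\
(1,1)&0.232&0.764&1.875&0.116
\end{array}$$
All four forms are positive definite.
\end{proof}

\subsection{Thin bands}\label{sec:thin}
Consider a compact family of configurations in which the curves $\gamma_e$ meet only at branch points, and do so transversally. Suppose that the $f_e$ are uniformly Lipschitz, and that $df_e$ has a nonzero limit at the branch points, uniformly in the family.

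The density $\cD$ vanishes where at most one band is present, and the bands overlap only within distance $O(\delta)$ of the branch points. After rescaling by $1/\delta$, they converge to straight strips. Consequently, as $\delta\to0$,
\begin{equation}\label{eq:thin}
I\ \longrightarrow\ 2P-\sum_x(\text{saving of the straight strips at }x),
\end{equation}
uniformly in the family and in the weights.

\begin{lemma}\label{lem:strips}
Let $\ell_1,\ell_3$ be linear coordinates on $\R^2$, and let $\ell_2=s(\ell_1+\ell_3)$ with $1/\sqrt2\leq s\leq1$. Then the strips $|\ell_i|\leq1$, with $\psi_i=\ell_i/2$ and weights $t_i$, have saving at least $G(t)$. If $s=1$, the saving is also at least $G'(t)$.
\end{lemma}

\begin{proof}
The common part of the strips has area at least $3$. On it, apply \eqref{eq:D2} with the inner product in which $d\ell_1$, $d\ell_3$ and $d\ell_1+d\ell_3$ have squared length $2/\sqrt3$. Since the density of the saving is nonnegative, the saving is at least
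$$\frac34\Big[\Big(4-\frac5{\sqrt3}\Big)\big(t_1t_3+st_2(t_1+t_3)\big)-\frac{t_1^2+t_3^2+s^2t_2^2}{\sqrt3}\Big].$$
For $s=1$, this is at least $G'(t)$. It is also at least $1.2\,m^2-0.86\sum(t_i-m)^2\geq G(t)$. For $s=1/\sqrt2$, its difference with $G$ has the rounded coefficients $0.233\,m^2-0.377\,ma+4.241\,a^2+0.799\,b^2$, so it is positive definite. The expression is concave in $s$, which covers the intermediate values.
\end{proof}

\section{The choice of weights}\label{sec:weights}

We now single out six-dimensional sets of weights on which the bounds of Section \ref{sec:energy} do not exceed $\Lambda$.

\subsection{The Siegel cone}
To weights $\nu$ we associate the tensor
$$A=\sum_e\nu_e\,v_e^2\in\Sym^2H.$$
The number $P$ depends only on $A$. If $A$ is positive definite, Williamson's theorem gives a symplectic basis in which $A=s_1(a_1^2+b_1^2)+s_2(a_2^2+b_2^2)$. Then $P=2(s_1^2+s_2^2)$ and $\det A=s_1^2s_2^2$. Here and below, determinants are taken in a symplectic or an integral basis.

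Let $\fS$ be the cone of positive definite tensors with $s_1=s_2$, or equivalently with
\begin{equation}\label{eq:det}
P=4\sqrt{\det A}.
\end{equation}
The $6$-manifold $\fS/\R_+$ is the Siegel space. Note that $P=0$ on $\overline\fS\setminus\fS$.

\begin{lemma}\label{lem:siegel}
Suppose that $A\in\fS$.
\begin{enumerate}
\item If $\eta$ is a $2$-form on $H$ with $\omega\wedge\eta=0$, then $\sum\nu_e\nu_f\,\omega(v_e,v_f)\,\eta(v_e,v_f)=0$.
\item If $g$ is a positive definite quadratic form on $H$ with symplectic eigenvalues $g_1,g_2$, then $\sum\nu_e\,g(v_e)\geq(g_1+g_2)\sqrt P$.
\item Suppose that $H$ has an inner product in which the $v_e$ are unit vectors and $A_*=\frac14\mathrm{Id}$ belongs to $\fS$. Then $A$ has eigenvalues $e^{\pm d_i}/(2C)$, where $d_1\geq d_2\geq0$, $c_i=\cosh d_i$ and $C=c_1+c_2$. Moreover,
$$P=\frac{4P(A_*)}{C^2},\qquad\tr A^2=\frac{c_1^2+c_2^2-1}{C^2}\leq\frac{(C-1)^2}{C^2}.$$
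\end{enumerate}
\end{lemma}

\begin{proof}
Write $s=s_1=s_2$. The sum in (1) depends only on $A$, and equals $2s^2(\eta(a_1,b_1)+\eta(a_2,b_2))=0$.

For (2), take a symplectic basis that diagonalizes $g$. The Hermitian matrix $A+is\,\omega^{-1}$ is positive semidefinite. So each of the two diagonal $2\times2$ blocks of $A$ has determinant at least $s^2$, and hence trace at least $2s=\sqrt P$.

Part (3) follows from the Cartan decomposition of $\mathrm{Sp}(4,\R)$, the identity $\tr A=1$, and \eqref{eq:det}.
\end{proof}

For a graph $K$, let $\Pi_K$ be the convex hull of the tensors $v_e^2$, and put $Z_K=\Pi_K\cap\overline\fS$. In view of \eqref{eq:2P} and \eqref{eq:thin}, only the points of $Z_K$ with $2P\geq\Lambda$ need attention.

\subsection{Octahedra}\label{sec:oct}
The edges of an octahedron $O$ form three $4$-cycles, its \emph{equators}. The form $P$ on $\R^{12}$ has eigenvalues $6,2,0,-2$ with multiplicities $1,3,2,6$. We decompose weights accordingly as
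$$\nu=\nu_0+\nu_++\nu_E+\nu_-,\qquad\nu_0\equiv\tfrac1{12}.$$
The null space $E$ consists of the vectors that are constant on each equator and have sum zero.

The kernel of $\nu\mapsto A$ is contained in $E$, and $\dim\Sym^2H=10$. So the kernel equals $E$ and the map is onto. It follows that $A_0=A(\nu_0)$ is, up to scale, the only tensor invariant under the rotations of the octahedron. The Hodge inner product on the cohomology of the Bolza surface is invariant, so $A_0\in\fS$.

Give $H$ the inner product in which $A_0=\frac14\mathrm{Id}$. The sum of $v_e^2$ over an equator is $4A_0$, so each equator is an orthonormal basis. Every edge is adjacent to two edges of each equator. Hence $\omega=\sqrt2\,\langle J\cdot,\cdot\rangle$ for an orthogonal complex structure $J$, and $Jv_e=(\pm v_f\pm v_{f'})/\sqrt2$, where $f,f'$ are the neighbours of $e$ in any given equator. Applying $J$ twice shows that $\langle v_e,v_f\rangle=\pm\frac12$ for edges on different equators.

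For $A\in\Pi_O$, the real weights that represent $A$ and have $\nu_E=0$ are therefore $\nu^\circ_e=\langle Av_e,v_e\rangle-\frac16$. Let $n_k$ be the maximum of $-\nu_e^\circ$ over the $k$th equator. Define $\nu(A)$ by adding $y_k$ to $\nu^\circ$ on the $k$th equator, where $y\in\R^3$ has least norm subject to $y_k\geq n_k$ and $\sum y_k=0$. This is a continuous, equivariant choice of nonnegative weights, and $\nu(A_0)=\nu_0$.

\begin{proposition}\label{prop:oct}
If $A\in Z_O$ and $2P\geq\Lambda$, then $\nu=\nu(A)$ satisfies $Q\leq\Lambda-\frac1{20}\|\nu-\nu_0\|^2$.
\end{proposition}

\begin{proof}
The inner products found above give
$$\tr A^2=\tfrac14+\|\nu_+\|^2+\|\nu_-\|^2,\qquad P=\tfrac12+2\|\nu_+\|^2-2\|\nu_-\|^2.$$
Use the notation of Lemma \ref{lem:siegel}(3), and put $u_i=\sinh d_i$ and $u=(u_1^2+u_2^2)^{1/2}$. Then $P=2/C^2$ and
$$\|\nu_-\|^2=\frac{u^2}{2C^2},\qquad\|\nu_+\|^2=\frac{(c_1-c_2)^2}{4C^2}.$$
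The hypothesis gives $C\leq2.184$. Since $c_1-c_2\leq C-2$ and $2u^2=C^2-4+(c_1-c_2)^2$, we obtain $u\leq0.634$ and
$$\|\nu_+\|^2\leq\frac{C-2}{2C}\,\|\nu_-\|^2\leq0.043\,\|\nu_-\|^2.$$

We turn to $\nu_E$. The two smallest eigenvalues of $A$ are $(c_i-u_i)/(2C)$. For edges on different equators, $v_e^2+v_f^2$ has nonzero eigenvalues $\frac32$ and $\frac12$. Also $c_1\geq\frac{\sqrt3}2+\frac12u_1\geq1.365\,u+\frac12u_1$. Hence, for $k\neq l$,
\begin{align*}
Cn_k&\leq\tfrac12u_1-\tfrac16c_1\leq\tfrac5{12}u_1-0.227\,u\leq0.19\,u,\\
C(n_k+n_l)&\leq\tfrac34u_1+\tfrac14u_2-\tfrac13c_1\leq\tfrac7{12}u_1+\tfrac14u_2-0.455\,u\leq0.19\,u.
\end{align*}
Put $r=0.19\,u/C$. These bounds and $\sum n_k\leq0$ imply $\sum\max(n_k,-r)\leq0$. So some admissible $y$ lies in $[-r,r]^3$, and any such $y$ has $\sum y_k^2\leq2r^2$. Thus $\|\nu_E\|^2\leq8r^2\leq0.58\,\|\nu_-\|^2$, and $\|\nu-\nu_0\|^2\leq1.623\,\|\nu_-\|^2$. Finally,
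\begin{align*}
Q-\Lambda&=(12\Lambda-6\sqrt2)\,\|\nu-\nu_0\|^2+2\sqrt2\,\big(\|\nu_+\|^2-\|\nu_-\|^2\big)\\
&\leq(1.585\cdot1.623-2.828\cdot0.957)\,\|\nu_-\|^2\leq-0.13\,\|\nu_-\|^2.\qedhere
\end{align*}
\end{proof}

\subsection{Prisms and wheels}
For these graphs the tensors $v_e^2$ are linearly independent, as the coordinates below show. So $A$ determines $\nu$. In choosing coordinates we may replace $\omega$ by $-\omega$, since this does not change $\fS$.

\begin{proposition}\label{prop:prism}
Let $K$ be a prism, and let $t^x$ be the triple of weights at the vertex $x$. If $A\in Z_K$ and $2P\geq\Lambda$, then $2P-\sum_xG(t^x)\leq0.8385<\Lambda$.
\end{proposition}

\begin{proof}
The two triangles span complementary symplectic planes. Their classes $a_i$ and $b_i$ can be signed so that $\sum a_i=\sum b_i=0$. The intersection numbers then force the other three classes to be $a_i+b_i$, after a common change of sign of the $b_i$.

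We may therefore identify $H$ with $\R^2\otimes\R^2$ so that the nine classes are the products $\epsilon_i\otimes\epsilon_j$, where $\epsilon_0,\epsilon_1,\epsilon_2$ are unit vectors of sum zero. Equal weights give $A_*=\frac14\mathrm{Id}$. This tensor has $P=4/9$, and its determinant in an integral basis is $1/81$. So $A_*\in\fS$ by \eqref{eq:det}.

The matrix $(\langle v_e,v_f\rangle^2)$ is the tensor square of a matrix with eigenvalues $\frac32,\frac34,\frac34$. Hence $\tr A^2\geq\frac14+\frac9{16}(S-\frac19)$. With $y=2/C$, Lemma \ref{lem:siegel}(3) gives
$$9P=4y^2,\qquad 9S\leq1+4(1-y)(3-y),$$
and the hypothesis implies $0.97\leq y\leq1$. Using $\sum w_x^2=P+2S$, we find
$$2P-\sum_xG(t^x)=\frac{271P+272S}{180}\leq\frac{1084\,y^2+272\,\big(1+4(1-y)(3-y)\big)}{1620}.$$
The right side is convex in $y$, and it is less than $0.8385$ at $y=0.97$ and at $y=1$.
\end{proof}

\begin{proposition}\label{prop:wheel}
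Let $A\in Z_K$.
\begin{enumerate}
\item If $K$ is a broken wheel, then $2P\leq0.838<\Lambda$.
\item If $K$ is a wheel and $2P\geq\Lambda$, then $2P-\sum_xG'(t^x)\leq0.83<\Lambda$, where $x$ ranges over the five vertices of the rim.
\end{enumerate}
\end{proposition}

\begin{proof}
Four consecutive rim classes form an integral basis, and the other classes are determined by their intersection numbers with it. We may index the rim classes by $\Z/5$ so that $\omega(r_j,r_{j+1})=1$ and $\sum r_j=0$. The spokes are then $r_{j-1}+r_{j+1}$.

Identify $H$ with $\{x\in\R^5:\sum x_i=0\}$ by $r_j=\epsilon_{j+1}-\epsilon_{j-1}$, where $(\epsilon_i)$ is the standard basis. The ten classes become the vectors $\epsilon_i-\epsilon_j$. Since $\omega(r_i,x)=-x_i$, the inverse of $\omega$ is, up to sign, the skew matrix $W$ with $W_{i,i+1}=1$ and $W_{i,i+2}=0$.

Consider the form $g(x)=\frac12\sum x_i^2-kx_2x_3$, where $0\leq k\leq1$. It equals $1$ on all classes except the spoke $\epsilon_2-\epsilon_3$. We have
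$$g_1^2+g_2^2=-\tfrac12\tr(Wg)^2=\frac{5-k^2}4,\qquad g_1^2g_2^2=\det g=\frac{(1+k)(5-3k)}{16}.$$
For $k=1/5$, this gives $(g_1+g_2)^2=1.24+\frac12\sqrt{5.28}>2.388$. Lemma \ref{lem:siegel}(2) now proves (1). For $k=0$, the same lemma shows that $P\leq4/(5+2\sqrt5)$ on a wheel. So in (2) we have
$$0.4195\leq P\leq0.4223.$$

Keep $k=0$, and let $\lambda_i$ be the eigenvalues of $4Ag$. They have mean $1$, and by \eqref{eq:det} their product is $5P^2\geq0.879$. Since $\frac32(\frac56)^3<0.879$, they are all at most $\frac32$. In this range, $\log\lambda\leq\lambda-1-\frac38(\lambda-1)^2$. Hence $\sum(\lambda_i-1)^2\leq0.344$, that is, $\tr(Ag)^2\leq0.2715$. On the other hand, let $N_i$ be the total weight of the classes that involve $\epsilon_i$. Then $\sum N_i=2$ and
$$\tr(Ag)^2=\tfrac12S+\tfrac14\sum N_i^2\geq\tfrac12S+\tfrac15.$$
Thus $S\leq0.143$.

Let $h$ be the total weight of the spokes. Apply Lemma \ref{lem:siegel}(1) to the form with $\eta(r_j,r_{j+1})=1$ and $\eta(r_j,r_{j+2})=2$. The product $\omega\eta$ equals $1$ on adjacent rim edges, and $-1$ or $-3$ on all other adjacent pairs. So the rim contributes at least half of $P$. By the Motzkin--Straus inequality \cite{MS} for the pentagon, its contribution is at most $\frac12(1-h)^2$. Hence $h\leq1-\sqrt P\leq0.353$.

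Let $S'\geq h^2/5$ be the contribution of the spokes to $S$. Then
\begin{align*}
2P-\sum_xG'(t^x)&=2P-0.417\,(P-h^2+S')+0.434\,(2S-S')\\
&\leq1.583\,P+0.868\,S+0.247\,h^2<0.83.\qedhere
\end{align*}
\end{proof}

\subsection{How the cells fit together}
All chains are semialgebraic and have coefficients in $\Z/2$. If $K$ is an octahedron or a wheel, let $[Z_K]$ be the sum of the $6$-simplices in a triangulation of $Z_K$.

\begin{proposition}\label{prop:cells}
For each prism and each broken wheel $F$, there is a $5$-chain $[Z_F]$ supported in $Z_F$, natural under $\Gamma$, such that
$$\partial[Z_K]=\sum_{F\subset K}[Z_F]$$
for every octahedron or wheel $K$. Each $F$ is contained in exactly two such graphs $K$.
\end{proposition}

\begin{proof}
We first list the facets of the $9$-dimensional polytope $\Pi_K$. For a wheel, they are obtained by deleting one edge. Deleting a spoke gives a broken wheel. Deleting a rim edge gives a \emph{triangulated hexagon}, by which we mean a $6$-cycle with three chords on the same side.

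For an octahedron, $\Pi_K$ is defined by $\sum n_k\leq0$. Its facets are simplices, obtained by deleting one edge from each equator. The deleted edges form a perfect matching, a path of length two together with a disjoint edge, a triangle, or a path of length three. The first case leaves a prism, the second a broken wheel, and the last two a triangulated hexagon.

Conversely, a prism is completed to an octahedron in exactly two ways, and lies in no wheel. A broken wheel lies in exactly one wheel and one octahedron. All these inclusions give facets.

Next we show that $\fS$ misses the interior of each hexagonal facet. Sign the classes $u_i$ of the sides, $i\in\Z/6$, so that $\omega(u_i,u_{i+1})=1$. Then $u_i+u_{i+2}+u_{i+4}=0$. The short chords have classes $u_i+u_{i+1}$ on one side of the hexagon and $u_i-u_{i+1}$ on the other. By reflection, we may assume that ours lie on the first side. The long chords there are disjoint from the chords on the other side, which forces their classes to be $u_i-u_{i+3}$.

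Define $\eta$ by $\eta(u_i,u_{i+2})=1$, and $\eta(u_i,u_j)=0$ for odd $i-j$. Then $\omega\wedge\eta=0$. On adjacent edges, the product $\omega\eta$ takes the following values:
\begin{itemize}
\item $0$ for two sides, and for a short chord and a side that it cuts off;
\item $2$ for two short chords;
\item $1$ in all other cases.
\end{itemize}
By Lemma \ref{lem:siegel}(1), the nine weights cannot all be positive.

Finally, two distinct hyperplanes meet $\fS/\R_+$ in a set of dimension at most four. Indeed, under $\Sym^2H\cong\mathfrak{sp}(4,\R)\cong\mathfrak{so}(2,3)\cong\bigwedge^2\R^5$, the cone $\fS$ is an open set of decomposable bivectors. Its projective Zariski closure is thus the Grassmannian $\mathrm{Gr}(2,5)$. The Picard group of the Grassmannian is generated by the hyperplane class, so its hyperplane sections are reduced and irreducible. Two distinct ones therefore have no common component.

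The set $\{P=0\}\subset\Pi_K$ consists of weights on matchings, and has dimension at most two. It follows that $\partial[Z_K]$ is carried by the $5$-dimensional pieces of $\fS/\R_+$ that lie in open facets. Such a piece has coefficient one exactly when the linear function defining the facet changes sign across it in $\fS/\R_+$. This condition depends only on $F$, and it defines $[Z_F]$.
\end{proof}

\section{The systolic inequality}\label{sec:proof}

We begin with an outline. Over an octahedral cell we use the bands of $g_*$. Over a wheel cell we use thin bands around hyperbolic geodesics, which depend only on the weighted graph. A collar attached to each octahedral cell interpolates between the two constructions. The resulting chain maps to $\cM$, with its boundary far out in the ends of $\cM$. We compute its degree at the Bolza surface.

\subsection{Proof of Proposition \ref{prop:bands}}
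Let $X_0\in\cM$ represent a surface other than the Bolza surface. Join it by a compact path $J\subset\cM$ to a point $X_*$ that represents the Bolza surface. Fix representatives of the finitely many $\Gamma$-orbits of octahedra and wheels. Each octahedron $O$ determines a point $Y_O\in\cT$ at which it is regular, and the functions $p_e$ of Section \ref{sec:metric} are defined on $Y_O$.

\medskip
\emph{Step 1: standard data.}
For a small $\kappa>0$, let $\nu'$ be the weights proportional to $(\nu_e-\kappa)_+$. By compactness, Propositions \ref{prop:prism} and \ref{prop:wheel} show that the functions
\begin{equation}\label{eq:bounds}
\min\Big\{2P,\ 2P-\sum G(t^x)\Big\},\qquad 2P,\qquad\min\Big\{2P,\ 2P-\sum G'(t^x)\Big\}
\end{equation}
are uniformly smaller than $\Lambda$ on $Z_K$, for prisms, broken wheels and wheels respectively. Fix $\kappa<1/12$ so small that this remains true on the segments from $\nu$ to $\nu'$.

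A graph \emph{fills} if the complementary regions of the union of its edges are disks containing at most one marked point. Let $N$ be the closed set of weights for which $\{e:\nu_e\geq\kappa/2\}$ fills. For $\nu\in N$, the weighted sum of the hyperbolic lengths of the $\gamma_e$ is proper on $\cT$ and strictly convex along Weil--Petersson geodesics \cite{Kerckhoff,Wolpert}. Its unique minimum $Y(\nu)$ is continuous and $\Gamma$-equivariant in $\nu$.

Call $\nu$ \emph{degenerate} if $\{e:\nu_e>\kappa/2\}$ does not fill. All weights outside the interior of $N$ are degenerate.

Given $Y\in\cT$ and $\nu$, realize the $\gamma_e$ as hyperbolic geodesics. They meet only at branch points. Let $d_e$ be the signed distance to $\gamma_e$. Fix a continuous function $\chi$ that equals $0$ on $[0,\kappa/2]$ and $1$ on $[\kappa,1]$. At an endpoint $x$ of $e$, put
$$k_e(x)=\prod_{f\ni x,\ f\neq e}|\sin\angle_x(\gamma_e,\gamma_f)|^{-\chi(\nu_f)}.$$
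Extend $k_e$ affinely along the two halves of $\gamma_e$, and constantly along its normals. Put $f_e=k_ed_e$. Suppose that $x$ is trivalent and all three of its weights exceed $\kappa$. Then the three differentials $df_e(x)$, suitably signed, have sum zero. This is the case $s=1$ of Lemma \ref{lem:strips}.

We also need a background metric. For a simple closed geodesic $\gamma$, let $m_\gamma(\nu)$ be the measure of the set of $s\in[\kappa/2,\kappa]$ for which $\gamma$ is isotopic to a lift of an essential boundary curve of a regular neighbourhood of $\{e:\nu_e>s\}$. Here a curve is essential if it has at least two marked points on each side. The numbers $m_\gamma$ are continuous in $\nu$.

The graphs $\{\nu_e>s\}$ are nested. So the geodesics with $m_\gamma>0$ are mutually disjoint, and none of them crosses a curve $\gamma_e$ with $\nu_e'>0$. If $\nu$ is degenerate, then each of these graphs has an essential boundary curve. There are at most $13$ of them, so some $m_\gamma$ is at least $\kappa/26$.

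Let $h$ be the hyperbolic metric of $Y$, with the term $T^2m_\gamma\,(d\operatorname{dist}_\gamma)^2$ added on each set $\{r<\operatorname{dist}_\gamma<2r\}$. The \emph{standard data} of $(Y,\nu)$ consist of the metric $h$, the weights $\nu'$, and the maps \eqref{eq:psi} defined by $f_e$ and a width $\delta_0$. The constants $r$, $T$ and $\delta_0$ are chosen in Step 3.

\medskip
\emph{Step 2: the chain.}
We form a compact $6$-chain $\mathcal C$, and attach a background metric and weighted bands to each of its points.

For each wheel $K$, take the part of $[Z_K]$ in $N$, with the standard data of $(Y(\nu),\nu)$.

For each octahedron $O$, take $[Z_O]$ with the weights $\nu(A)$, the hyperbolic metric of $Y_O$, and the bands defined by $p_e$ and $\delta=1$. Attach a collar $\partial[Z_O]\times[0,1]$, along which the following changes are made in turn.
\begin{enumerate}
\item[(a)] The width $\delta$ decreases from $1$ to $\delta_0$.
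\item[(b)] The functions $p_e$ move linearly to $d_e$, and $\nu$ moves linearly to $\nu'$. The zero sets of $p_e$ and $d_e$ agree, by the reflection symmetries of $Y_O$.
\item[(c)] The functions move to $f_e$ through $k_e^\tau d_e$, $0\leq\tau\leq1$.
\item[(d)] The stretching parameter grows from $0$ to $T$.
\end{enumerate}
We arrive at the standard data of $(Y_O,\nu)$. Over the part of $\partial[Z_O]$ in $N$, attach a second collar. Along it we use standard data, while $Y$ moves from $Y_O$ to $Y(\nu)$ in the contractible space $\cT$.

The data at the end of the second collar depend only on the weighted graph, and are $\Gamma$-equivariant. By Proposition \ref{prop:cells}, these ends and the facets of the wheel cells match in pairs modulo $\Gamma$, and we glue them. The remaining boundary $\partial\mathcal C$ carries standard data with degenerate weights.

\medskip
\emph{Step 3: the map to $\cM$ and its energy.}
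Only finitely many curves and a compact subset of $\cT$ have been used. Choose $r$ so small that, for any one set of data, the stretched annuli are embedded, mutually disjoint, and at a definite distance from the curves with $\nu'_e>0$.

At a point of $\partial\mathcal C$, one of these essential annuli has $h$-modulus at least a fixed multiple of $T$. Choose $T$ so large that no surface in $J$ contains an essential annulus of that modulus. Then take $\delta_0$ so small that the bands of positive weight miss the stretched annuli.

We claim that, for small $\delta_0$, the quantity $I$ is uniformly smaller than $\Lambda$ on the collars and on the wheel cells. It suffices to bound it by \eqref{eq:bounds}, up to an error that tends to zero with $\delta_0$.
\begin{itemize}
\item Over broken wheels, this follows from \eqref{eq:2P} and \eqref{eq:thin}.
\item Over prisms, use \eqref{eq:2P} and Lemma \ref{lem:shrink} during (a). Afterwards use \eqref{eq:thin} and Lemma \ref{lem:strips}. On $Y_O$, the three curves at a vertex have directions $0,\pi/4,\pi/2$. So the parameter $s$ equals $1/\sqrt2$ during (b), equals $2^{(\tau-1)/2}$ during (c), and equals $1$ from then on.
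\item Over wheels, use \eqref{eq:thin} and Lemma \ref{lem:strips} with $s=1$ at the rim vertices.
\end{itemize}
At a vertex where one of the three weights vanishes, no condition on the strips is needed, since $G$ and $G'$ are then nonpositive. This proves the claim.

Now apply Lemma \ref{lem:select} to the weighted differentials of the bands, with the same $\varepsilon$ on all pieces. We obtain a continuous map
$$X\colon\mathcal C\to\cM$$
and a band system on each surface $X(t)$. On the stretched annuli, the conformal structure is that of $h$. Hence $X(\partial\mathcal C)\cap J=\emptyset$.

Call the points $A_0\in Z_O$ \emph{centres}. By Lemma \ref{lem:lens}(2), the centre of $Z_O$ is mapped to the class of $Y_O$. We claim that, for small $\varepsilon$,
\begin{equation}\label{eq:strict}
\cE<\Lambda\quad\text{at every point of $\mathcal C$ other than the centres.}
\end{equation}
Near a centre, $|M_2|/M_0=O(\|\nu-\nu_0\|)$ uniformly on $\Sigma$. Using the inner product from the last sentence of Lemma \ref{lem:D} as a competitor in \eqref{eq:reg}, we obtain
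$$\cE\leq Q+O(\varepsilon\|\nu-\nu_0\|^2).$$
Proposition \ref{prop:oct} then gives \eqref{eq:strict} on a fixed punctured neighbourhood of the centre. On the rest of $Z_O$, the bound $I\leq\min\{2P,Q\}$ is uniformly smaller than $\Lambda$, by the same proposition. There, and on the other pieces of $\mathcal C$, Lemma \ref{lem:select} gives \eqref{eq:strict}.

\medskip
\emph{Step 4: the degree.}
By Lemma \ref{lem:coarea} and Proposition \ref{prop:metric}, every band system on the Bolza surface has $\cE\geq\Lambda$. So by \eqref{eq:strict}, the set $X^{-1}(X_*)$ consists of centres. A regular octahedral configuration of labelled points determines its edge graph, so exactly one centre is mapped to $X_*$. We show that the local degree there is odd.

The centre lies in the interior of $\Pi_O$, so near it $Z_O$ is an open subset of the Siegel space. Lift $X$ locally to $\cT$, and compose it with the period map $\cT\to\fS/\R_+$, which is a local diffeomorphism in genus two. We obtain a germ of a self-map of the Siegel space that fixes $A_0$, with $A_0$ isolated in its fibre.

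This germ commutes with the group $V\cong(\Z/2)^2$ of half-turns about the vertex axes of the octahedron. The orbits of $V$ on the edges are the equators. So by Section \ref{sec:oct}, the only invariant tensors are the multiples of $A_0$, and the tangent space at $A_0$ is a sum of nontrivial characters of $V$. Its mod $2$ Euler class $\mathsf e$ is a product of nonzero linear forms in the polynomial ring $H^*(BV;\Z/2)$, and hence is nonzero. The germ multiplies the equivariant Thom class by its local degree $d$. Restricting to the fixed point gives $\mathsf e=d\,\mathsf e$, so $d$ is odd.

Thus $X$ has degree one modulo $2$ over $X_*$. Since $X(\partial\mathcal C)$ misses $J$, it has the same degree over $X_0$. Hence $X_0=X(t)$ for some $t\in\mathcal C$. The point $t$ is not a centre, and \eqref{eq:strict} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:main}}
If $g$ is not conformal to the Bolza surface, then Proposition \ref{prop:bands} and Lemma \ref{lem:coarea} give $\sys_H(g)^2<\Lambda\Area(g)$.

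On the Bolza surface, take the twelve maps $\psi_e=p_e/2$ with equal weights. By Lemma \ref{lem:lens}(2), we have $\sum\nu_e|d\psi_e|_{g_*}=\frac16$, so the energy is $6L/36=\Lambda$. Lemma \ref{lem:coarea} gives $\sys_H(g)^2\leq\Lambda\Area(g)$. In the case of equality, $\sum\nu_e|d\psi_e|_g$ is constant as well, so $g$ is a constant multiple of $g_*$.

The statements for $\sys$ follow from $\sys\leq\sys_H$. By Proposition \ref{prop:metric}, the metric $g_*$ attains equality for both systoles. It is a uniform limit of smooth metrics, so the constant is also optimal among smooth metrics. \qed

\begin{thebibliography}{99}
\bibitem{AB} L. Ahlfors and L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. 72 (1960), 385--404.
\bibitem{Bavard} C. Bavard, \emph{In\'egalit\'e isosystolique pour la bouteille de Klein}, Math. Ann. 274 (1986), 439--441.
\bibitem{Besse} A. Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.
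\bibitem{Bryant} R. Bryant, \emph{On extremals with prescribed Lagrangian densities}, arXiv:dg-ga/9406001.
\bibitem{Calabi} E. Calabi, \emph{Extremal isosystolic metrics for compact surfaces}, S\'emin. Congr. 1, Soc. Math. France, 1996, 167--204.
\bibitem{CV} O. Chodosh and N. Vikman, \emph{Macroscopic scalar curvature bounds on surfaces}, arXiv:2609.00186.
\bibitem{Clark} D. Clark, \emph{One dimensional perturbations of restricted shifts}, J. Analyse Math. 25 (1972), 169--191.
\bibitem{Gromov} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983), 1--147.
\bibitem{HZ} M. Headrick and B. Zwiebach, \emph{Convex programs for minimal-area problems}, arXiv:1806.00449.
\bibitem{IMV} T. Ikonen, D. Marti and N. Vikman, \emph{Systolic inequalities for metric surfaces via filling minimality}, arXiv:2607.22290.
\bibitem{KSLoewner} M. Katz and S. Sabourau, \emph{Hyperelliptic surfaces are Loewner}, Proc. Amer. Math. Soc. 134 (2006), 1189--1195.
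\bibitem{KSCAT} M. Katz and S. Sabourau, \emph{An optimal systolic inequality for CAT(0) metrics in genus two}, Pacific J. Math. 227 (2006), 95--107.
\bibitem{KS26} M. Katz and S. Sabourau, \emph{Klein bottle and optimal systolic inequality for nonpositively curved surfaces}, arXiv:2609.06705.
\bibitem{Kerckhoff} S. Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. 117 (1983), 235--265.
\bibitem{Li} Q. Li, \emph{Every closed oriented surface of positive genus is Loewner}, arXiv:2609.04284.
\bibitem{MM} R. MacPherson and M. McConnell, \emph{Explicit reduction theory for Siegel modular threefolds}, Invent. Math. 111 (1993), 575--625.
\bibitem{MS} T. Motzkin and E. Straus, \emph{Maxima for graphs and a new proof of a theorem of Tur\'an}, Canad. J. Math. 17 (1965), 533--540.
\bibitem{NZ} U. Naseer and B. Zwiebach, \emph{Extremal isosystolic metrics with multiple bands of crossing geodesics}, arXiv:1903.11755.
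\bibitem{Pu} P. M. Pu, \emph{Some inequalities in certain nonorientable Riemannian manifolds}, Pacific J. Math. 2 (1952), 55--71.
\bibitem{Sabourau} S. Sabourau, \emph{Systoles des surfaces plates singuli\`eres de genre deux}, Math. Z. 247 (2004), 693--709.
\bibitem{Wolpert} S. Wolpert, \emph{Geodesic length functions and the Nielsen problem}, J. Differential Geom. 25 (1987), 275--296.
\end{thebibliography}

\end{document}
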